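# Exact slowdown asymptotics for ballistic random walks in a nestling random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** A ballistic random walk in a nestling i.i.d. environment on $\mathbb Z^d$ can be delayed by traps. We determine the exact logarithmic asymptotics of such a delay in every dimension $d\ge2$, assuming uniform ellipticity and Sznitman's condition (T). The annealed probability of a linear slowdown at time $n$ is $\exp\{-(\chi+o(1))(\ln n)^d\}$, where $\chi\in(0,\infty)$ is the value of a variational problem over the profiles of a trap. The same constant governs the tails of the regeneration times and of the quenched Green function. An annealed slowdown is produced by exactly one trap, outside which the walk keeps its usual velocity. In almost every environment the slowdown probability is instead $\exp\{-n\,e^{-(1+o(1))(d\ln n/\chi)^{1/d}}\}$.

**Résumé.** Pour une marche aléatoire balistique en milieu i.i.d. de type « nestling » sur $\mathbb Z^d$, $d\ge2$, nous obtenons l'asymptotique logarithmique exacte des probabilités de ralentissement, moyennées et à milieu fixé. La constante est la valeur d'un problème variationnel portant sur le profil d'un piège unique.

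## 1. Introduction

Random walks in random environments have served for fifty years as a model of transport in disordered media. A characteristic effect of the disorder is slowdown: a walk with nonzero velocity may lag far behind its typical position with a probability that is not exponentially small. In one dimension this was quantified by Dembo, Peres, and Zeitouni [4] after averaging over the medium, and by Gantert and Zeitouni [5] in a fixed medium. There the walk is reversible and a trap is a valley of an explicit potential. No such potential exists in higher dimensions.

The multidimensional problem was taken up by Sznitman [12, 13, 14] and later by Berger [3], whose upper and lower bounds do not match. This paper obtains the exact asymptotics. We first describe the model, the earlier results, and the idea behind our approach. The theorems are stated in Section 2.

### 1.1. The model

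Let $d\ge2$. An environment $\omega$ attaches to each $x\in\mathbb Z^d$ a probability vector $\omega_x$ on the $2d$ unit vectors $e$. Under $\mathbb P$ these vectors are i.i.d. and satisfy $\omega_x(e)\ge\kappa>0$. We write $\mathcal S$ for the support of their law and only consider environments with values in $\mathcal S$.

Under the *quenched* law $P_x^\omega$, the walk $(X_n)$ starts at $x$ and jumps from $y$ to $y+e$ with probability $\omega_y(e)$. The *annealed* law $P$ is the joint law of $\omega$ and of the walk started at $0$. The corresponding expectations are $\mathbb E$, $E_x^\omega$, and $E$.

Two hypotheses are in force throughout.

* **Condition (T).** For all $l$ in a nonempty open set of directions, the annealed probability of reaching $\{x\cdot l\le -L\}$ before $\{x\cdot l\ge L\}$ decays exponentially in $L$.
* **Nestling.** The origin is interior to the convex hull of the support of the drift $\sum_e\omega_0(e)e$.

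Condition (T) is equivalent to several formally weaker conditions [6]. Two recent preprints derive it from directional transience ([8] and [17, Corollary 5]), but we do not use them.

### 1.2. Previous results

Under (T), $X_n/n$ converges almost surely to a constant $v\ne0$, and (T) holds in every direction $l$ with $v\cdot l>0$ [13, 14]. We label the axes so that $v_1>0$, and call $x_1$ the *level* of $x$.

A time $n\ge1$ is a *regeneration time* if the walk is strictly below the level of $X_n$ before $n$ and never below it afterwards. The regeneration times $\tau_1<\tau_2<\cdots$, together with $\tau_0:=0$, cut the path into *blocks*. Block $i$ has duration and radius
$$D_i:=\tau_i-\tau_{i-1},\qquad R_i:=\max_{\tau_{i-1}\le n\le\tau_i}|X_n-X_{\tau_{i-1}}|.$$

**Theorem 1** (Sznitman and Zerner [15], Sznitman [13]). *With positive $P$-probability the walk never visits a negative level. Under the law $\hat P$ conditioned on this event the blocks are i.i.d. Under $P$ they are independent, and those with $i\ge2$ have the same law as under $\hat P$. Moreover $D_1$ has all moments, $R_1$ has an exponential moment, and $v=E[X_{\tau_2}-X_{\tau_1}]/E[D_2]$.*

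**Theorem 2** (Rassoul-Agha and Seppäläinen [10, Section 2]). *There is $\alpha<1/2$ such that $\mathbb E\big[|E_0^\omega[X_n]-E[X_n]|^2\big]=O(n^{2\alpha})$.*

These are the only facts about the model that we borrow.

Call $O\subset\mathbb R^d$ a *slowdown set* if it is open, meets the segment $[0,v]$, and does not have $v$ in its closure. Sznitman [13, 14] proved that, for large $n$,
$$e^{-C(\ln n)^d}\le P[X_n/n\in O]\le e^{-(\ln n)^s}$$
for every $s<2d/(d+1)$. Berger [3] reached every $s<d$ when $d\ge4$, deduced a quenched bound, and conjectured the same for $d=2,3$. Peretz [9] settled the case $d=3$. To our knowledge, the literature leaves open in every dimension whether $(\ln n)^{-d}\ln P[X_n/n\in O]$ converges.

### 1.3. A single trap: heuristics

Our guide is Zamparo's analysis of the Lévy-Lorentz gas [16]. There an annealed large fluctuation comes from one exceptional gap of the medium, in which the particle gets caught. Once the time spent in that gap is removed from the clock, the remaining motion obeys the law of large numbers. The probability of the fluctuation is thus reduced to that of the gap. A typical sample offers no such gap, so quenched probabilities are far smaller.

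We apply this single big jump principle with a trap in place of the gap. The difficulty is that a gap is one random variable with a prescribed tail, whereas a trap is a collective object whose tail has to be found.

Say that a function $V$ is a *supersolution at $x$* if
$$\sum_e\omega_x(e)\,e^{V(x+e)-V(x)}\le1 .$$
If $V$ is a well of depth $h$ and a supersolution away from its bottom, then the walk needs a time of order at least $e^h$ to climb out. Suppose that $V(x)\approx h\,w(x/h)$, and that sustaining a slope $p$ costs the environment a factor $e^{-J(p)}$ per site. Then the trap should have probability $\exp\{-h^d\int J(\nabla w)\}$, and the cheapest profile $w$ should prevail.

## 2. Main results and discussion

### 2.1. The cost of a trap

Let $\Lambda_\ell:=\{1,\dots,\ell\}^d$ and $\bar\Lambda_\ell:=\{0,\dots,\ell+1\}^d$. For $p\in\mathbb R^d$ and $\epsilon>0$, let $\mathcal E_\ell(p,\epsilon)$ be the event that some $V:\bar\Lambda_\ell\to\mathbb R$ with $|V(x)-p\cdot x|\le\epsilon\ell$ is a supersolution at every site of $\Lambda_\ell$. Set
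$$J_\epsilon(p):=\liminf_{\ell\to\infty}-\frac{\ln\mathbb P[\mathcal E_\ell(p,\epsilon)]}{\ell^{d}},\qquad J(p):=\sup_{\epsilon>0}J_\epsilon(p).$$
These are Borel functions with values in $[0,\infty]$, and $J(0)=0$. We also need the compact set
$$\mathcal K:=\Big\{p\in\mathbb R^d:\ \sum_e\pi(e)e^{p\cdot e}\le1\text{ for some }\pi\in\mathcal S\Big\}.$$

A *profile* is a compactly supported Lipschitz function $w:\mathbb R^d\to[-1,0]$ with $w(0)=-1$ such that:

* **(W1)** every sublevel set $\{w\le t\}$ is connected;
* **(W2)** if $\psi$ is $C^2$ and $w-\psi$ has a local minimum at $x\ne0$, then $\nabla\psi(x)\in\mathcal K$.

The constant of this paper is
$$\chi:=\inf\Big\{\int_{\mathbb R^d}J(\nabla w(x))\,dx:\ w\text{ is a profile}\Big\}.$$
Let $G(x)$ be the expected number of visits to $x$ under $P_x^\omega$. Our first result identifies its tail.

**Theorem 3.** *We have $0<\chi<\infty$ and*
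$$\lim_{h\to\infty}\frac{\ln\mathbb P[G(0)\ge e^h]}{h^{d}}=-\chi .$$

The proof, in Section 4, has two main ingredients. The first is that a trap of depth $h$ may be taken to have diameter $O(h)$, which gives compactness. The second is a way to assemble a trap of any size from independent tiles.

Tiles joined by thin corridors were used by Basu, Ganguly, and Sly [2] in first passage percolation. Here a corridor could let the walk out, and no monotonicity in $\omega$ is available to prevent it. Property (W2) resolves this. Every slope that occurs in a limiting trap can be sustained by a *constant* environment, and such environments can fill the corridors.

Supersolutions that are linear up to a small correction also appear in Rosenbluth's formula for quenched large deviations [11].

### 2.2. Annealed slowdown

**Theorem 4.** *Let $O$ be a slowdown set.*

*(i) For every $i\ge1$, $\ \lim_{t\to\infty}(\ln t)^{-d}\ln P[D_i>t]=-\chi$.*

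*(ii) $\lim_{n\to\infty}(\ln n)^{-d}\ln P[X_n/n\in O]=-\chi$.*

*(iii) Fix $\epsilon\in(0,1/4]$. Conditionally on $X_n/n\in O$, the following holds with probability tending to one. Exactly one of the first $n$ blocks lasts longer than $n^\epsilon$. Its radius is at most $(\ln n)^{d+1}$, and the time $\Theta_n$ spent in it before time $n$ satisfies $|X_n-(n-\Theta_n)v|\le n^{5/6}$.*

The limit does not depend on $O$, because all delays proportional to $n$ require the same depth $\ln n+O(1)$. Part (iii) is the single big jump principle for this model. The proof is in Section 5.

### 2.3. Quenched slowdown

**Theorem 5.** *Let $O$ be a slowdown set. For $\mathbb P$-almost every $\omega$,*
$$\lim_{n\to\infty}\frac1{(\ln n)^{1/d}}\,\ln\frac{n}{-\ln P_0^\omega[X_n/n\in O]}=\Big(\frac d\chi\Big)^{1/d}.$$

In a fixed environment the walk must use the best trap among the $n^{d-o(1)}$ sites that it can afford to reach. The depth $h$ of that trap solves $\chi h^d=d\ln n$. The proof is in Section 6.

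We do not compute $\chi$ in closed form, and we leave open the existence and uniqueness of an optimal profile.

## 3. Preliminaries to the proofs

The aim of this section is Corollary 1, which confines a trap of depth $h$ to a region of size $O(h)$. Constants $c,C>0$ may change from line to line, and $\|\cdot\|$ is the supremum norm. The scale $r$ is always a power of $2$ not smaller than a large constant $r_0$, itself a power of $2$. Events indexed by $r$ are *rare* if their probability is $O(r^{-A})$ for every $A$.

### 3.1. Crossing a box

Define the transversal coordinate
$$\Pi x:=(x_2,\dots,x_d)-\frac{x_1}{v_1}(v_2,\dots,v_d).$$
Let $\mu$ be the mean level increment of the second block. The vector $\Pi(X_{\tau_2}-X_{\tau_1})$ is centered, and we write $\mu\Sigma$ for its covariance. The matrix $\Sigma$ is invertible, since a block has displacement $e_1$, or $e_1+e_j$ for any $j\ge2$, with positive probability. Let $\gamma_r$ be the centered Gaussian law with covariance $r\Sigma$, and let $\varphi_r$ be its density.

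Consider the box
$$B_r(x):=\{y\in\mathbb Z^d:\ -(\ln r)^2<y_1-x_1<r,\ |\Pi(y-x)|<\sqrt r\ln r\}.$$
Let $p_r(x,A)$ be the $P_x^\omega$-probability that the walk first leaves $B_r(x)$ at a site $y$ with $y_1=x_1+r$ and $\Pi y\in A$. The next lemma is proved in Appendix A.

**Lemma 1.** *There is $\delta\in(0,1)$ such that, outside a rare set of environments, $p_r(0,A)\ge\gamma_r(A)-r^{-\delta}$ for all axis-parallel cubes $A\subset\mathbb R^{d-1}$.*

Put $a:=\delta/(d+1)$ and $\rho_r:=r^{1/2-a}$. An *$r$-cell* is a cube $C_r(y):=y+[-\rho_r/2,\rho_r/2)^{d-1}$. Let $\xi_r(x)$ be the least $\xi\ge0$ such that
$$p_r(x,\Pi x+A)\ge e^{-\xi}\big(\gamma_r(A)-r^{-\delta}\big)\quad\text{for all $r$-cells }A.$$
It depends only on the environment in $B_r(x)$. Only cells within distance $C\sqrt{r\ln r}$ of the origin impose a constraint, so ellipticity gives $\xi_r(x)\le Cr$. By Lemma 1, the event $\xi_r(0)>0$ is rare.

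**Lemma 2.** *For each $\epsilon>0$ there is $\lambda\in(0,1]$ such that $\mathbb E[\exp\{\lambda r^{-\epsilon}\xi_r(0)\}]\le1+r^{-4d}$ for all $r\ge r_0$.*

*Proof.* Any finite number of scales is handled by taking $\lambda$ small. It therefore suffices to give an induction step for $r$ above a threshold that does not depend on $\lambda$. Let $k$ be the power of $2$ in $[(\ln r)^2,2(\ln r)^2)$, let $m:=r/k$, and set
$$\Xi_i:=\max\{\xi_m(x):x\in B_r(0),\ x_1=im\},\qquad 0\le i<k .$$

Fix $y$ with $|y|\le C\sqrt{r\ln r}$. If $x_1=im$ and $\Pi x\in C_m(iy/k)$, then the cell $C_m((i+1)y/k)-\Pi x$ lies within $C\sqrt m$ of the origin. Its $\gamma_m$-measure is at least $cm^{-a(d-1)}\ge2m^{-\delta}$, whence
$$p_m\big(x,C_m((i+1)y/k)\big)\ge e^{-\Xi_i}/r .$$
All these boxes $B_m(x)$ lie in $B_r(0)$, and $C_m(y)\subset C_r(y)$. The strong Markov property gives
$$\xi_r(0)\le k\ln r+\sum_{i<k}\Xi_i.$$

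The $\Xi_i$ with indices of equal parity are independent. The induction hypothesis gives $\mathbb E[\exp\{\lambda m^{-\epsilon}\Xi_i\}]\le1+r^dm^{-4d}\le1+1/r$. Since $4r^{-\epsilon}\le m^{-\epsilon}$, the Cauchy–Schwarz inequality yields
$$\mathbb E[\exp\{2\lambda r^{-\epsilon}\xi_r(0)\}]\le e^{2r^{-\epsilon}k\ln r}(1+1/r)^{k/2}\le4 .$$
A second use of it gives $\mathbb E[\exp\{\lambda r^{-\epsilon}\xi_r(0)\}]\le1+2\,\mathbb P[\xi_r(0)>0]^{1/2}\le1+r^{-4d}$. ∎

### 3.2. Escaping to infinity

Set $\mathsf e(x):=\inf_{z}P_x^\omega[X_n\ne z\text{ for all }n\ge1]$. We bound this quantity from below by leading the walk along a randomly chosen route. The use of a random direction goes back to Berger [3]. The point for us is that the distant parts of the route are much harder to obstruct than the near ones.

**Proposition 1.** *There are constants $C_0,c,\beta>0$ and $M_j<\infty$ with the following property. For every large integer $h$ there are events $\mathcal F_j$, $j\ge0$, such that:*

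*(i) $\mathcal F_j$ depends only on the sites with $\|x\|\le M_jh$;*

*(ii) $\mathbb P[\mathcal F_j]\le\exp\{-c\,2^{\beta j/8}h^d\}$;*

*(iii) $\mathsf e(0)\ge e^{-C_0h}$ if no $\mathcal F_j$ occurs.*

*Proof.* **The route.** Let $\beta:=a/8$. Stage $j$ consists of $n_j:=\lceil hr^{3\beta}\rceil$ steps at scale $r=2^jr_0$. Number all the steps consecutively from $0$, let $r(i)$ be the scale of step $i$, and put $t_i:=\sum_{l<i}r(l)$.

Let $\nu_r$ be the probability proportional to $\varphi_r$ on
$$\{g\in\rho_r\mathbb Z^{d-1}:\ g\cdot\Sigma^{-1}g\le2ar\ln r\}.$$
It is symmetric, with second moment $O(r)$. Comparing the normalizing sum with a Gaussian integral gives $\nu_r(g)\le(1+Cr^{-a/2})\rho_r^{d-1}\varphi_r(g)$.

On an auxiliary space with law $\mathbf P$, take independent variables $Z$, uniform on $[-1,1]^{d-1}$, and $g_i$, with law $\nu_{r(i)}$. Define
$$y_i:=s_iZ+\sum_{l<i}g_l,\qquad s_0:=hr_0,\qquad s_{i+1}:=s_i+r(i)^{1/2-2\beta}.$$
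Write $r=r(i)$. The preceding stage, or the choice of $s_0$, ensures that $s_i\ge chr^{1/2+\beta}$. Hence every cube $K$ of side $3\sqrt r\ln r$ satisfies
$$\mathbf P[y_i\in K]\le Ch^{1-d}r^{-\beta/2}.\tag{1}$$

**The cost of a step.** Let $u_i:=r^{1/2-2\beta}Z$ and $L_i:=g_i\cdot\Sigma^{-1}u_i/r$. Suppose that $x_1=t_i$ and $\Pi x\in C_r(y_i)$. The points of $C_r(y_{i+1})-\Pi x$ have the form $g_i+u_i+O(\rho_r)$, so on this cell
$$\varphi_r\ge\varphi_r(g_i)\exp\{-L_i-Cr^{-a/2}\}.$$
In particular the cell has Gaussian measure at least $cr^{-ad}=cr^{a-\delta}$. Since $a/2=4\beta$, we obtain
$$p_r\big(x,C_r(y_{i+1})\big)\ge\nu_r(g_i)\exp\{-\xi_r(x)-L_i-Cr^{-4\beta}\}.\tag{2}$$

**The events $\mathcal F_j$.** In stage $j$, partition $\mathbb R^{d-1}$ into a grid of cubes $K$ of side $3\sqrt r\ln r$. Let $\eta_{i,K}$ be the maximum of $\xi_r(x)$ over the sites with $x_1=t_i$ and $\Pi x\in\bigcup_{y\in K}C_r(y)$. Write $\eta_i$ for its value at the cube containing $y_i$, and set
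$$Y_j:=\sum_{i\text{ in stage }j}\mathbf E[\eta_i]=\sum_{i,K}\mathbf P[y_i\in K]\,\eta_{i,K}.$$
In this stage $t_i$ and $|y_i|$ are bounded by $h$ times a constant depending on $j$. So $Y_j$ has the locality required in (i).

Lemma 2 with $\epsilon=\beta/4$ gives $\mathbb E[\exp\{\lambda r^{-\beta/4}\eta_{i,K}\}]\le1+r^{-2}$. By Jensen's inequality,
$$\mathbb E[e^{t\eta_{i,K}}]\le e^{Ct/r}\qquad\text{for }0\le t\le\lambda r^{-\beta/4}.$$
The parities of $i$ and of the coordinates of $K$ split the $\eta_{i,K}$ into $2^d$ classes, each made of independent variables. Take $T:=ch^{d-1}r^{\beta/4}$ with $c$ small. Then (1) and Hölder's inequality give $\mathbb E[e^{TY_j}]\le e^{CTn_j/r}$. Therefore
$$\mathcal F_j:=\{Y_j>Cn_j/r+hr^{-\beta/8}\}$$
satisfies (ii). If no $\mathcal F_j$ occurs, then $\sum_jY_j\le Ch$.

**The escape.** Fix $z$. Let $\mathcal A$ be the auxiliary event that $z\notin B_{r(i)}(x)$ for all $i$ and all $x$ with $x_1=t_i$ and $\Pi x\in C_{r(i)}(y_i)$. At most two values of $i$ are compatible with the level of $z$. Hence (1) gives $\mathbf P[\mathcal A]\ge1/2$ for large $h$.

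Given $Z$, choose a site of level $0$ with transversal coordinate in $C_{r_0}(y_0)$. On $\mathcal A$ it differs from $z$. Since $d\ge2$, we can force the walk to it in at most $Ch$ steps, avoiding $z$ at positive times. Then require the walk to cross $N$ boxes in succession, leaving box $i$ at level $t_{i+1}$ in the cell $C_{r(i)}(y_{i+1})$.

Different values of $(g_0,\dots,g_{N-1})$ give disjoint events. Summing (2) over them and averaging over $Z$, we get
$$P_0^\omega[X_n\ne z\text{ for }1\le n<N]\ge\kappa^{Ch}\,\mathbf E[e^{-\Phi_N}\mathbf 1_{\mathcal A}],\qquad\Phi_N:=\sum_{i<N}\big(\eta_i+L_i+Cr(i)^{-4\beta}\big).$$
The $L_i$ are orthogonal with $\mathbf E[L_i^2]\le Cr(i)^{-4\beta}$, and $\sum_ir(i)^{-4\beta}\le Ch$. If no $\mathcal F_j$ occurs, it follows that $\mathbf E|\Phi_N|\le Ch$ for all $N$. Jensen's inequality, conditionally on $\mathcal A$, bounds the right-hand side from below by $e^{-C_0h}$. Letting $N\to\infty$ proves (iii). ∎

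Let $u(x):=P_x^\omega[X_n\ne0\text{ for all }n\ge0]$.

**Corollary 1.** *(i) $\mathbb P[G(0)\ge e^h]\le e^{-ch^d}$ for large $h$.*

*(ii) For all $\epsilon,K>0$ there is $M$ such that, for large $h$,*
$$\mathbb P\big[u(x)<e^{-\epsilon h}\text{ for some }\|x\|\ge Mh\big]\le e^{-Kh^d}.$$

*Proof.* Part (i) follows from $G(0)\le1/\mathsf e(0)$.

For (ii), apply Proposition 1 with $\lfloor\epsilon h/C_0\rfloor$ in place of $h$. Choose $j_1$ so that $\mathcal F^{\rm far}:=\bigcup_{j>j_1}\mathcal F_j$ has probability at most $e^{-2Kh^d}$. The event $\mathcal F^{\rm near}:=\bigcup_{j\le j_1}\mathcal F_j$ has probability at most $e^{-c'h^d}$ for some $c'>0$. It depends only on sites within an integer distance $L=O(h)$ of the origin.

Consider the shells $\{\|x\|=3kL\}$ for $1\le k\le N$, with $N>4K/c'$ fixed. The events that $\mathcal F^{\rm near}$, translated to some site of shell $k$, occurs are independent. Each has probability at most $e^{-c'h^d/2}$. Moreover, the shells contain only polynomially many sites at which $\mathcal F^{\rm far}$ could occur.

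Thus, outside an event of probability at most $e^{-Kh^d}$, some shell has $\mathsf e\ge e^{-\epsilon h}$ at all its sites. A walk started on or beyond this shell must visit it before reaching $0$. The strong Markov property completes the proof. ∎

## 4. The cost of a trap: proof of Theorem 3

We shall use two elementary facts. If $V$ is a supersolution at $x$, then so is $\theta V$ for $\theta\in[0,1]$, by Jensen's inequality. So is any $U$ with $U(x)=V(x)$ and $U\le V$ at the neighbors of $x$.

### 4.1. The upper bound

Let $-K:=\limsup_hh^{-d}\ln\mathbb P[G(0)\ge e^h]$. We show that $K\ge\chi$, and may assume that $K<\infty$. Fix $\epsilon\in(0,1)$ and put $H:=(1-\epsilon)h$. By Corollary 1(ii), for $M$ large the event
$$\mathcal G_h:=\{G(0)\ge e^h,\ u(x)\ge e^{-\epsilon h}\text{ for all }\|x\|\ge Mh\}$$
also satisfies $\limsup_hh^{-d}\ln\mathbb P[\mathcal G_h]=-K$.

**A discrete well.** On $\mathcal G_h$ define
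$$V:=\min\{0,\ \epsilon h+\ln(u+e^{-h})\}.$$
Since $u$ is harmonic off the origin, $V$ is a supersolution at every $x\ne0$. It vanishes for $\|x\|\ge Mh$, and $\min V=V(0)=-H$. Ellipticity and the relation $\sum_e\omega_0(e)u(e)=1/G(0)\le e^{-h}$ show that $V$ changes by at most $\ln(2/\kappa)$ along each edge.

If $V(x)<0$, then the component of $\{V\le V(x)\}$ containing $x$ also contains $0$. Indeed, this component is finite. At a minimizer of $V$ on it other than $0$, the supersolution property forces all neighbors to be minimizers too. A finite set cannot contain all the neighbors of all its points, so $0$ is a minimizer.

**A limiting profile.** The multilinear interpolations $w_h$ of $x\mapsto V(Hx)/H$ belong to a fixed compact set of Lipschitz functions. A finite covering argument gives $w$ in this set such that
$$\limsup_{h\to\infty}h^{-d}\ln\mathbb P\big[\mathcal G_h,\ \sup|w_h-w|\le\eta\big]=-K\quad\text{for every }\eta>0.\tag{3}$$
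In particular $w$ is the uniform limit of rescaled wells $V_n$ as above, with depths $H_n\to\infty$. We check that $w$ is a profile.

If $w(x)<0$, the lattice paths just found have, after rescaling, a connected subsequential Hausdorff limit. It joins $x$ to $0$ inside $\{w\le w(x)\}$. This gives (W1).

For (W2) we use the standard argument for monotone schemes [1]. We may suppose that the minimum of $w-\psi$ at $x\neq0$ is strict. Then $V_n-H_n\psi(\cdot/H_n)$ has local minima at sites $x_n$ with $x_n/H_n\to x$. Hence
$$V_n(x_n+e)-V_n(x_n)\ge\nabla\psi(x)\cdot e-o(1).$$
The supersolution property at $x_n$ and the compactness of $\mathcal S$ give $\nabla\psi(x)\in\mathcal K$.

**Its cost.** Fix $\epsilon',\sigma>0$, and consider the open cubes $Q$ of the grid $\sigma\mathbb Z^d$ that meet a fixed bounded neighborhood of the support of $w$. None contains the origin. Say that $p$ *fits* $Q$ if $w$ is within $\epsilon'\sigma/4$, on $Q$, of an affine function with slope $p$. Let $m(Q)$ be the supremum of $J_{\epsilon'}(p)$ over the slopes that fit $Q$, with $m(Q):=0$ if there are none.

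Suppose that $p$ fits $Q$ and that the event in (3) occurs with $\eta=\epsilon'\sigma/4$. Then, for large $h$, a fixed translate of $\mathcal E_\ell(p,\epsilon')$ occurs inside $HQ$, with $\ell:=\lfloor\sigma H\rfloor-3$. Events in different cubes are independent, so (3) implies
$$K\ge(1-\epsilon)^d\sum_Q\sigma^dm(Q).$$

By Rademacher's theorem, for almost every $x$ the slope $\nabla w(x)$ fits the cube containing $x$ for all small dyadic $\sigma$. Fatou's lemma gives $K\ge(1-\epsilon)^d\int J_{\epsilon'}(\nabla w)$. Letting $\epsilon'\downarrow0$, monotone convergence gives $K\ge(1-\epsilon)^d\chi$. As $\epsilon$ is arbitrary, $K\ge\chi$.

### 4.2. Building a trap

The first lemma supplies the environments that fill the corridors.

**Lemma 3.** *For each $\theta\in(0,1)$ there are $s,b,q>0$ such that, whenever $\operatorname{dist}(p,\theta\mathcal K)\le2s$,*
$$\mathbb P\Big[\sum_e\omega_0(e)e^{p\cdot e}\le e^{-b|p|}\Big]\ge q .\tag{4}$$

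*Proof.* By compactness it suffices to prove (4), with some $b$ and $q$, near each point of $\theta\mathcal K$.

Nestling and compactness of the sphere give $b,q\in(0,1)$ such that, in every direction, the drift has component at most $-2b$ with probability at least $q$. Since $e^t\le1+t+t^2$ for $|t|\le1$, this proves (4) for $|p|\le b$.

If $0\ne p\in\theta\mathcal K$, choose $\pi\in\mathcal S$ such that $t\mapsto\sum_e\pi(e)e^{tp\cdot e}$ is at most $1$ at $t=1/\theta$. This function is strictly convex and equals $1$ at $t=0$, so it is less than $1$ at $t=1$. The strict inequality persists near $(\pi,p)$, and every neighborhood of $\pi$ has positive probability. ∎

In particular, for $|p|\le s$ we have $p\in\mathcal K$ and $J(p)\le\ln(1/q)$. Thus $\min\{s|x|-1,0\}$ is a profile of finite cost, and $\chi<\infty$.

Inequality (4) leaves no room for errors when $p=0$. The second lemma, proved in Appendix B, removes all zero slopes away from the bottom of a profile. A member of a family of functions is *active* at $x$ if it attains the minimum of the family there.

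**Lemma 4.** *Let $w$ be a profile supported in a closed cube $\mathcal D$ centered at $0$, and let $\zeta>0$. There are $\lambda>0$ and finitely many functions $f_y(x)=c(y)+|x-y|^2/(2\lambda)$ whose minimum $\tilde w$ has the following properties.*

*(i) $|\tilde w-w|\le\zeta$ on $\mathcal D$.*

*(ii) If $f_y$ is active at $x\in\mathcal D$ and $|x|\ge\zeta$, then $\nabla f_y(x)\ne0$ and $\operatorname{dist}(\nabla f_y(x),\mathcal K)\le\zeta$.*

*(iii) $|\nabla\tilde w-\nabla w|\le\zeta$ on $\mathcal D$ outside a set of measure at most $\zeta$.*

Say that there is an *$(h,M)$-trap* at $z$ if, for all $t\ge0$,
$$P_z^\omega\big[\text{the walk leaves }z+[-Mh,Mh]^d\text{ by time }t\big]\le(t+1)e^{-h}.$$
This event depends only on the environment in that cube.

**Proposition 2.** *For every $\chi'>\chi$ there is $M$ such that, for all large $h$, an $(h,M)$-trap at the origin has probability at least $e^{-\chi'h^d}$.*

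*Proof.* **Parameters.** Fix a profile $w$ with $I:=\int J(\nabla w)<\infty$, and a cube $\mathcal D$ centered at $0$ whose interior contains its support. In this proof $C$ depends only on $w$ and $\mathcal D$. Fix $\theta\in(0,1)$ and take $s,b,q$ from Lemma 3. For small $\eta>0$ put
$$\epsilon:=s\eta/10,\qquad\zeta:=\min\{\eta^2,\epsilon/(4d)\},$$
and take $\tilde w$ from Lemma 4.

Consider the interior points of $\mathcal D$ with $|x|>\zeta$ at which exactly one $f_y$ is active and $\nabla\tilde w$ lies on no coordinate axis. They form an open set, which has full measure in $\mathcal D\cap\{|x|>\zeta\}$ because $d\ge2$. Inside it choose finitely many closed axis-parallel cubes $Q$ with disjoint interiors, covering it up to measure $\zeta$, on each of which $\nabla\tilde w$ oscillates by at most $\zeta$.

Discard the cubes in which the exceptional set of Lemma 4(iii) has density above $\eta$. The remaining cubes cover $\mathcal D$ up to measure $C\eta$. In each of them we can pick a value $p_Q$ of $\nabla w$ such that
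$$|\nabla\tilde w-p_Q|\le2\zeta\text{ on }Q,\qquad |Q|\,J(p_Q)\le\frac1{1-\eta}\int_QJ(\nabla w).\tag{5}$$

By compactness there is $m>0$ with two properties. First, $\theta|\nabla f_y(x)|\ge m$ in the situation of Lemma 4(ii). Second, $\theta\nabla\tilde w$ stays at distance at least $m$ from the coordinate axes on every $Q$.

Since $J_\epsilon\le J$, for each $Q$ we can fix an integer $\ell=\ell_Q$, as large as we wish, with
$$\mathbb P[\mathcal E_\ell(p_Q,\epsilon)]\ge\exp\{-\ell^d(J(p_Q)+\eta)\}.\tag{6}$$
Finally, let $H\to\infty$ with all these choices frozen.

**A deterministic frame.** Put $F(x):=\theta H\tilde w(x/H)$. Pack each $HQ$ with disjoint translates $\Lambda$ of $\Lambda_\ell$, called *tiles*, such that $\bar\Lambda\subset HQ$. At most $C\eta H^d$ sites of $H\mathcal D$ lie in no tile.

Take a smooth nondecreasing function $\phi$ that vanishes on $(-\infty,\eta/4]$, equals $6\epsilon$ on $[\eta,\infty)$, and has $\phi'\le s$. For a tile $\Lambda$, let $a_1,\dots,a_{2d}$ be the signed distances to the faces of $\bar\Lambda$, positive inside. Define
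$$B_\Lambda:=\ell\min_j\phi(a_j/\ell),\qquad W:=F+\sum_\Lambda B_\Lambda .$$
For large $\ell$, the bump $B_\Lambda$ vanishes at every site outside $\Lambda$ and at the neighbors of such a site.

To each site $x\in H\mathcal D$ with $|x|\ge\zeta H$ we attach a slope $p(x)$. Outside the tiles it is $\theta\nabla f_y(x/H)$, for an active $f_y$. Inside a tile we add $\phi'(a_j(x)/\ell)\nabla a_j$, for a minimizing $j$. As $\nabla a_j$ is a coordinate direction, in both cases
$$|p(x)|\ge m,\qquad\operatorname{dist}(p(x),\theta\mathcal K)\le2s .$$
Bounding each minimum by its active member and using Taylor's formula, we get $W(x+e)-W(x)\le p(x)\cdot e+bm$ once the $\ell_Q$ and $H$ are large.

Call $x$ *aligned* if $\omega_x$ satisfies the inequality inside (4) with $p=p(x)$. This has probability at least $q$, and **$W$ is a supersolution at every aligned site**.

**Filling a tile.** Suppose that the translate of $\mathcal E_\ell(p_Q,\epsilon)$ occurs on a tile $\Lambda$. Multiply the function it provides by $\theta$ and add a constant. By (5) and the choice of $\zeta$, this gives a supersolution $V$ on $\Lambda$ with
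$$F+\epsilon\ell\le V\le F+5\epsilon\ell\quad\text{on }\bar\Lambda.\tag{7}$$
The set $A:=\{x\in\Lambda:V(x)>W(x)\}$ is then contained in the rim of $\Lambda$ of width $\eta\ell$, which has at most $2d\eta\ell^d$ sites.

For a subset $A$ of the rim, let $\mathcal E_A$ be the event that some $V$ satisfies (7), exceeds $W$ in $\Lambda$ exactly on $A$, and is a supersolution on $\Lambda\setminus A$. These events cover the translate of $\mathcal E_\ell(p_Q,\epsilon)$. Each $\mathcal E_A$ is independent of the environment on $A$.

Fix the most likely $A$, and call $\Lambda$ *filled* if $\mathcal E_A$ occurs and all sites of $A$ are aligned. Then
$$\mathbb P[\Lambda\text{ is filled}]\ge(q/2)^{2d\eta\ell^d}\,\mathbb P[\mathcal E_\ell(p_Q,\epsilon)].$$

Let $\mathcal T$ be the event that all tiles are filled and all other sites of $H\mathcal D$ with $|x|\ge\zeta H$ are aligned. By independence, (5), and (6),
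$$-H^{-d}\ln\mathbb P[\mathcal T]\le\frac I{1-\eta}+C\eta\ln(2/q).\tag{8}$$

**Gluing.** On $\mathcal T$, set $U:=\min\{V,W\}$ on each tile, with the function $V$ of that tile, and $U:=W$ elsewhere. Then $U\le W$ everywhere. We claim that $U$ is a supersolution at each $x\in H\mathcal D$ with $|x|\ge\zeta H$.

If $x$ lies in no tile, or in the set $A$ of its tile, then $U(x)=W(x)$ and $x$ is aligned, so the claim holds. Otherwise $U(x)=V(x)\le W(x)$. By (7) this forces $B_\Lambda(x)>0$, so all neighbors of $x$ belong to $\Lambda$ and satisfy $U\le V$. Since $V$ is a supersolution at $x$, the claim holds again.

By Lemma 4(i), $U\le-(\theta-C\eta)H$ for $|x|\le\zeta H+1$, and $U\ge-C\eta H$ on the outer boundary of $H\mathcal D$. Hence, as long as the walk stays in $H\mathcal D$, each step increases the expectation of $e^{U(X_n)}$ by at most $e^{-(\theta-C\eta)H}$. Optional stopping gives
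$$P_0^\omega[\text{the walk leaves }H\mathcal D\text{ by time }t]\le(t+1)e^{-(\theta-2C\eta)H}.$$

Take $H:=h/(\theta-2C\eta)$. In view of (8), it remains to choose $I$ close to $\chi$, then $\theta$ close to $1$, and then $\eta$ small. This order is legitimate because $q$ depends only on $\theta$. ∎

### 4.3. The lower bound

In an $(h,M)$-trap the mean exit time is at least $ce^h$. It is also at most the sum of $G(x)$ over the cube. So some site of the cube has $G(x)\ge ch^{-d}e^h$. Translation invariance and Proposition 2 give
$$\liminf_{h\to\infty}h^{-d}\ln\mathbb P[G(0)\ge e^h]\ge-\chi .$$
Together with Section 4.1 this proves the limit in Theorem 3. Corollary 1(i) then shows that $\chi>0$. ∎

## 5. Annealed slowdown: proof of Theorem 4

### 5.1. The lower bounds

Fix $\chi'>\chi$ and take $M$ from Proposition 2. For a large integer $t'$, put $h:=\ln(4t')$ and $z:=(\lceil Mh\rceil+1)e_1$. Let $\mathcal B$ be the event that the walk does the following, in order:

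1. it goes straight to $z$;
2. it stays in $z+[-Mh,Mh]^d$ for $t'$ steps;
3. it goes straight to level $2z_1$;
4. it never goes below that level again.

If there is an $(h,M)$-trap at $z$, the first three requirements have quenched probability at least $\kappa^{Ch}/2$. The fourth involves an independent part of the environment. Hence
$$P[\mathcal B]\ge e^{-\chi'h^d-Ch},\tag{9}$$
and, given $\mathcal B$, the last portion of the path has law $\hat P$.

On $\mathcal B$ no negative level is visited, and one of the first $2z_1$ blocks lasts at least $t'/(2z_1)$. Choosing $t':=\lceil t(\ln t)^2\rceil$ gives $P[\mathcal B]\le2z_1\hat P[D_1>t]$ for large $t$. Since
$$P[D_i>t]=\hat P[D_1>t]\le C\,P[D_1>t]\qquad(i\ge2),\tag{10}$$
the lower bound in (i) follows from (9).

Next choose $\varsigma\in(0,1)$ with $\varsigma v\in O$, and take $t':=\lfloor(1-\varsigma)n\rfloor$. The law of large numbers under $\hat P$ gives $P[X_n/n\in O\mid\mathcal B]\to1$. The lower bound in (ii) follows.

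### 5.2. The upper bound for one block

Let $L:=(\ln t)^{d+1}$ and $\epsilon\in(0,1)$. If $D_1>t$ and $R_1\le L$, then some site with $|x|\le L$ is visited more than $ctL^{-d}$ times. The quenched probability of more than $N$ visits to $x$ is at most $(1-1/G(x))^N$. Therefore
$$P[D_1>t]\le Ce^{-cL}+CL^d\Big(\mathbb P[G(0)\ge t^{1-\epsilon}]+\exp\{-ct^\epsilon L^{-d}\}\Big).$$
Theorem 3 and (10) complete the proof of (i).

### 5.3. Removing the trap from the clock

We now proceed as [16] does with the longest gap. Fix $\epsilon\in(0,1/4]$ and $\vartheta>0$. Call a block of index at most $n$ *long* if $D_i>n^\epsilon$, and let $\Theta_n$ be the time spent in long blocks before time $n$.

The vectors $(X_{\tau_i}-X_{\tau_{i-1}}-D_iv)\mathbf 1_{\{D_i\le n^\epsilon\}}$ are independent and bounded by $2n^{1/4}$. For $i\ge2$ their mean is $O(n^{-2})$, because $D_2$ has all moments. Fix an integer $N$ with $N\epsilon^d>2$. Outside an event of probability at most $e^{-2\chi(\ln n)^d}$, the following three statements hold for large $n$:

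* the first $n$ partial sums of these vectors have norm at most $n^{4/5}$, by Hoeffding's inequality;
* $R_i\le(\ln n)^{d+1}$ for all $i\le n$, by Theorem 1;
* there are at most $N$ long blocks, by part (i) and independence.

Together they imply that $|X_n-(n-\Theta_n)v|\le n^{5/6}$. If moreover $|X_n-nv|>\vartheta n$, then $\Theta_n\ge\vartheta n/2$, so one block lasts at least $\vartheta n/(2N)$. By part (i),
$$P[|X_n-nv|>\vartheta n]\le\exp\{-(\chi+o(1))(\ln n)^d\}.\tag{11}$$
For small $\vartheta$ this completes the proof of (ii).

The probability of having such a block together with a second long block is at most $\exp\{-(\chi+\chi\epsilon^d+o(1))(\ln n)^d\}$. By (ii), this is negligible compared with $P[X_n/n\in O]$, and so is the exceptional event above. This proves (iii). ∎

## 6. Quenched slowdown: proof of Theorem 5

Put $h_n:=(d\ln n/\chi)^{1/d}$ and fix $\epsilon\in(0,1)$. The passage from annealed to quenched bounds is in the spirit of [5].

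**Upper bound on the probability.** Choose $\vartheta\in(0,1)$ with $\operatorname{dist}(v,O)>4\vartheta$. For $2^{k-1}<n\le2^k$, let $N:=\lceil\exp\{(1+\epsilon)h_{2^k}\}\rceil$. By (11),
$$P[|X_N-Nv|>\vartheta N]\le2^{-kd(1+\epsilon)}$$
for large $k$. Markov's inequality and the Borel–Cantelli lemma show that, almost surely for large $k$,
$$P_x^\omega[|X_N-x-Nv|>\vartheta N]\le6^{-1/\vartheta}\quad\text{for all }|x|\le2^k .$$

Cut the time interval into $m:=\lfloor n/N\rfloor$ windows of length $N$ and a remainder. If $X_n/n\in O$, then in at least $\vartheta m$ windows the displacement differs from $Nv$ by more than $\vartheta N$. The Markov property gives
$$P_0^\omega[X_n/n\in O]\le2^m6^{-m}=3^{-m}.$$

**Lower bound on the probability.** Let $h:=(1-\epsilon)h_n$. By Proposition 2, for suitable $M$ an $(h,M)$-trap has probability at least $n^{-d(1-\epsilon)}$. Disjoint cubes are independent. So, by the Borel–Cantelli lemma, almost surely for large $n$ there is such a trap at a site $z$ with $|z|\le n^{1-\epsilon/2}$.

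Choose $\varsigma\in(0,1)$ with $\varsigma v\in O$, and put $t:=\lfloor e^h/4\rfloor$. Force the walk to $z$. Then repeat $\lfloor(1-\varsigma)n/t\rfloor$ times the following cycle: stay in the trap for $t$ steps and return to $z$ by a shortest path. Each cycle has probability at least $e^{-Ch}$. Finally, force the walk back to $0$.

The time left is $\varsigma n+o(n)$. The law of large numbers holds under $P_0^\omega$ for almost every $\omega$, so the walk then ends in $nO$ with probability tending to one. Hence
$$-\ln P_0^\omega[X_n/n\in O]\le Cn^{1-\epsilon/2}+Cnhe^{-h}.$$
Letting $\epsilon\downarrow0$ in the two bounds proves the theorem. ∎

## Appendix A. Proof of Lemma 1

**Annealed estimates.** Let $T_t$ be the hitting time of level $t$. Let $S_i:=\Pi(X_{\tau_{i+1}}-X_{\tau_1})$, which is a centered random walk. By Theorem 1 and the inequalities of Bernstein and Rosenthal, outside a rare event we have, for all $i,i'\le2r$,
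$$R_i<(\ln r)^2,\qquad|S_i|\le\tfrac12\sqrt r\ln r,\qquad|X_{\tau_i}\cdot e_1-i\mu|+|\tau_i-iE[D_2]|\le r^{0.55},$$
and also $|S_i-S_{i'}|\le r^{0.31}$ when $|i-i'|\le r^{0.6}$.

On this event, the block containing time $T_t$ has index $t/\mu+O(r^{0.55})$. The block containing time $n:=\lfloor r/v_1\rfloor$ has index $r/\mu+O(r^{0.55})$. With $b:=\lceil(\ln r)^2\rceil$, we deduce:

* **(a)** the walk first leaves $B_r(0)$ at time $T_r$;
* **(b)** $|\Pi X_{T_t}-S_{\lfloor t/\mu\rfloor}|\le r^{1/3}$ for $0\le t\le r$, and $|\Pi X_n-S_{\lfloor r/\mu\rfloor}|\le r^{1/3}$;
* **(c)** $|X_{T_t}-X_{T_{t-b}}|\le4b^2$ for $b\le t\le r$.

Let $\mathsf m_r(x)$ be the $P_x^\omega$-mean of $\Pi(y-x)$, where $y$ is the exit point from $B_r(x)$. For $x=0$, both $\Pi y$ and $\Pi X_n$ are within $Cr^{1/3}$ of the centered variable $S_{\lfloor r/\mu\rfloor}$ in $L^1(P)$, by (a) and (b). Theorem 2 therefore gives, for some $\eta\in(0,1/12]$,
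$$\mathbb E|\mathsf m_r(0)|\le C(r^{1/3}+r^\alpha)\le Cr^{1/2-2\eta}.\tag{12}$$

**A chain of smaller boxes.** Let $k$ be the power of $2$ in $(r^{\eta/4}/2,r^{\eta/4}]$ and let $m:=r/k$, so that $k\le m^{\eta/2}$. Let $\hat X_0:=0$, and let $\hat X_{i+1}$ be the site at which the walk subsequently leaves $B_m(\hat X_i)$. Put
$$\Delta_i:=\Pi(\hat X_{i+1}-\hat X_i),\qquad\Gamma_i:=\sum_{l<i}\Delta_l\Delta_l^{\mathsf T}.$$
We always have $|\Delta_i|\le C\sqrt m\ln r$. Let $\mathcal R$ be the event that (a)–(c) hold, that $\hat X_i$ is reached at time $T_{im}$ for all $i\le k$, and that
$$\sum_{i<k}|\mathsf m_m(\hat X_i)|\le C_1\sqrt m(\ln r)^3,\qquad\|\Gamma_k-r\Sigma\|_{\rm op}\le C_1rk^{-1/4}.\tag{13}$$
We claim that $\mathcal R^c$ is rare if $C_1$ is large. The statement about $\hat X_i$ follows from (a) at scale $m$ and a union bound over the starting sites in $B_r(0)$.

For the first bound in (13), call $x$ *bad* if $|\mathsf m_m(x)|>m^{1/2-\eta}$. By (12) this has probability at most $Cm^{-\eta}$. For $1\le i<k$, consider the event that a bad site of level $im$ lies within $4b^2$ of $X_{T_{im-b}}$. Given the environment below level $im-b$ and the path up to $T_{im-b}$, it has probability at most $Cb^{2d}m^{-\eta}$. It is determined by the corresponding data for $i+2$.

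Hence the probability that it occurs for $b$ indices of the same parity is at most $2(Ckb^{2d}m^{-\eta})^b$, which decays faster than any power of $r$. Otherwise, by (c), at most $2b+1$ of the sites $\hat X_i$ with $i<k$ are bad, and the first bound follows.

For the second bound, (b) allows us to replace $\Delta_i$ by $S_{\lfloor(i+1)m/\mu\rfloor}-S_{\lfloor im/\mu\rfloor}$. This changes $\Gamma_k$ by at most $Ckr^{1/3}\sqrt m\ln r\le rk^{-1/4}$. The new increments are independent, have covariance $m\Sigma+O(1)$, and have all $L^p$ norms $O(\sqrt m)$. By Rosenthal's inequality, the sum of their tensor squares is within $O(m\sqrt k)=O(rk^{-1/2})$ of $r\Sigma$ in every $L^p$. This proves the claim.

**Comparison with the Gaussian law.** We use Lindeberg's method. Put $\sigma:=\sqrt r\,k^{-1/12}$. Given a cube $A$, take a smooth $f$ with $0\le f\le\mathbf 1_A$ that equals $1$ at distance at least $\sigma$ from $A^c$, and whose derivatives of order $j\le3$ are bounded by $C\sigma^{-j}$. Then $\int f\,d\gamma_r\ge\gamma_r(A)-Ck^{-1/12}$.

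For a nonnegative definite matrix $\Gamma$, let $g(y,\Gamma)$ be the mean of $f$ under the Gaussian law with mean $y$ and covariance $\Gamma$. Suppose that $\Gamma':=\Gamma-\Delta\Delta^{\mathsf T}$ is also nonnegative definite. Then $g(y,\Gamma)$ is the mean of $g(y+\mathcal N\Delta,\Gamma')$ for a standard normal $\mathcal N$, and Taylor's formula gives
$$g(y+\Delta,\Gamma')-g(y,\Gamma)=\nabla_yg(y,\Gamma)\cdot\Delta+O(|\Delta|^3\sigma^{-3}).\tag{14}$$

Let $\bar\Gamma:=r\Sigma+C_1rk^{-1/4}\,\mathrm{Id}$. Set $N_i:=\nabla_yg(\Pi\hat X_i,\bar\Gamma-\Gamma_i)$ when this matrix is nonnegative definite, and $N_i:=0$ otherwise. The sum
$$\mathcal M:=\sum_{i<k}N_i\cdot\big(\Delta_i-\mathsf m_m(\hat X_i)\big)$$
satisfies $E_0^\omega[\mathcal M]=0$ and $|\mathcal M|\le r$.

On $\mathcal R$ all the matrices $\bar\Gamma-\Gamma_i$ are nonnegative definite. Summing (14) and using (13), we find on $\mathcal R$ that
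$$\Big|f(\Pi\hat X_k)-\int f\,d\gamma_r-\mathcal M\Big|\le C\Big(\frac{\sqrt m(\ln r)^3}\sigma+\frac{km^{3/2}(\ln r)^3}{\sigma^3}+\frac{rk^{-1/4}}{\sigma^2}\Big)\le Ck^{-1/12}.$$
Taking quenched expectations,
$$p_r(0,A)\ge\gamma_r(A)-Ck^{-1/12}-(1+r)P_0^\omega[\mathcal R^c].$$
The event $\mathcal R$ does not depend on $A$. By Markov's inequality, $P_0^\omega[\mathcal R^c]\le r^{-2}$ outside a rare set of environments. The lemma follows with $\delta:=\eta/50$. ∎

## Appendix B. Proof of Lemma 4

Let $L$ be the Lipschitz constant of $w$. We start from the inf-convolution [7]
$$w_\lambda(x):=\min_{y\in\mathbb R^d}\Big\{w(y)+\frac{|x-y|^2}{2\lambda}\Big\}.$$
Every minimizer satisfies $|x-y|\le2L\lambda$, and $w_\lambda\to w$ uniformly as $\lambda\downarrow0$. If $|x|\ge\zeta>2L\lambda$, then $y\ne0$, and (W2) gives $(x-y)/\lambda\in\mathcal K$.

Suppose that $w$ is differentiable at $x$, and write $y=x-\lambda p$. The expression in braces equals
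$$w(x)+\lambda\big(|p|^2/2-\nabla w(x)\cdot p+o(1)\big),$$
uniformly for $|p|\le2L$. So all minimizing slopes $p$ tend to $\nabla w(x)$.

Fix $\lambda$ with $2L\lambda<\min\{\zeta,1\}$, so small that $|w_\lambda-w|\le\zeta/2$. We also require that, outside a subset of $\mathcal D$ of measure $\zeta/2$, all minimizing slopes are within $\zeta/2$ of $\nabla w(x)$.

Let $\mathcal D'$ be the cube obtained by enlarging $\mathcal D$ by one unit on each side, and let $\mathbb G:=\sigma\mathbb Z^d\cap\mathcal D'$. For $y\in\mathbb G$ put
$$c(y):=\min\ \max_{0\le i\le n}\Big\{w(y_i)+\frac{i\sigma^2}\lambda\Big\},$$
where the minimum is over nearest-neighbor paths $y=y_0,\dots,y_n=0$ in $\mathbb G$. This defines the functions $f_y$, $y\in\mathbb G$.

If $y\ne0$ and $y'$ is the second vertex of an optimal path, then $c(y)\ge c(y')+\sigma^2/\lambda$. Hence $f_y(y)>f_{y'}(y)$, so $f_y$ is not active at its only critical point. This proves the first assertion in (ii).

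Clearly $c\ge w$. We show that $c-w\to0$ uniformly as $\sigma\downarrow0$. Fix $\sigma'>0$. By (W1), the set $\{w\le w(y)\}\cap\mathcal D'$ is connected and contains $y$ and $0$. Following the cubes of mesh $\sigma'$ that meet it, we obtain for $\sigma<\sigma'$ a path in $\mathbb G$ from $y$ to $0$. This path has at most $C(\sigma')/\sigma$ steps, and $w\le w(y)+CL\sigma'$ along it. Therefore
$$c(y)\le w(y)+CL\sigma'+C(\sigma')\sigma/\lambda ,$$
and it suffices to let first $\sigma$ and then $\sigma'$ tend to zero.

It follows that $\tilde w\to w_\lambda$ uniformly on $\mathcal D$ as $\sigma\downarrow0$. Moreover, every limit point of pairs $(x,y)$ with $f_y$ active at $x\in\mathcal D$ is a minimizing pair for $w_\lambda$. For small $\sigma$ this gives (i), the second assertion in (ii) by compactness, and (iii) by bounded convergence. ∎
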